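\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\w{\omega}
\def\e{\varepsilon}
\def\ind{\mathbf 1}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cN{\mathcal N}
\newcommand{\vx}[2]{\langle #1,#2\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{Coalescence estimates for the corner growth model\\ with general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove coalescence estimates for planar directed last-passage percolation without
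exact solvability and without a curvature hypothesis. Two geodesics of length $N$ with
adjacent starting points and adjacent endpoints are disjoint with probability between
$c/N$ and $C\log N/N$, on average over any arc of directions on which the limit shape is
not flat. This is the exponent predicted by KPZ scaling. More generally, in most
directions the geodesics between two segments of length $o(\sqrt{N})$ all pass through
one vertex with high probability. For semi-infinite geodesics we give a bound that holds
simultaneously over an interval of directions, and deduce that the random set of
directions in which coalescence fails has Hausdorff dimension zero. The weights can be
gamma distributed with shape at least one, or of the form $X+Y$ with $Y$ exponential and
$X$ an arbitrary independent variable with more than four moments.
\end{abstract}

\tableofcontents

\section{Introduction}

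Optimal paths in a planar random environment tend to merge. For semi-infinite geodesics
with a fixed direction this was shown in first-passage percolation (FPP) by Licea and
Newman \cite{LN}. The corresponding results for directed last-passage percolation, also
called the corner growth model (CGM), are due to Ferrari and Pimentel \cite{FP} and
Coupier \cite{Cou} for exponential weights, and to Georgiou, Rassoul-Agha and
Sepp\"al\"ainen \cite{GRS} for general weights.

The quantitative theory is well developed when the model is exactly solvable. For
exponential weights, the tail of the coalescence time was studied by Pimentel \cite{Pim},
Basu, Sarkar and Sly \cite{BSS}, Zhang \cite{Zha}, and Sepp\"al\"ainen and Shen \cite{SS},
and its dependence on the direction by Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}.
In Brownian last-passage percolation, Hammond \cite{Ham} bounded by $\e^{3/2+o(1)}$ the
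probability that two disjoint geodesics of length $N$ join two segments of length
$\e N^{2/3}$. Bates, Ganguly and Hammond \cite{BGH22} showed that the exponent $3/2$ is
sharp. At the lattice scale $\e=N^{-2/3}$, Kardar--Parisi--Zhang (KPZ) universality thus
predicts that neighboring geodesics are disjoint with probability of order $N^{-1}$,
whatever the weight distribution.

Sepp\"al\"ainen and Shen \cite{SS} left two matters for future work: estimates beyond the
solvable models, and estimates beyond a single fixed direction. On the first, the
principal advance is due to Dembin, Elboim and Peled \cite{DEP}. Under a mild hypothesis
on the limit shape, they proved that planar FPP geodesics whose endpoints are within
distance $N^{1/8-\e}$ share most of their edges. On the second, Janjigian, Rassoul-Agha
and Sepp\"al\"ainen \cite{JRS23} described coalescence in all directions at once, under
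hypotheses that they could verify for exponential weights. Following \cite{OAI}, they
have since proved for general weights that the limit shape is differentiable
\cite{JRS26a} and that no vertex has three geodesics into one direction \cite{JRS26b}.
Their remaining hypothesis, the \emph{jump condition}, is stated as open in
\cite{JRS26b}. It asserts that each Busemann increment changes with the direction only at
isolated points.

\emph{This paper obtains the exact disjointness exponent for a large class of
non-solvable weights, together with estimates that hold over intervals of directions.}
The contributions are the following (details in Section \ref{s:main}).
\begin{enumerate}[(i)]\itemsep=1pt
\item An inequality, uniform in the endpoints, that bounds the probability that two
geodesics are disjoint by a second difference of the \emph{mean} passage time, up to one
logarithm (Theorem \ref{t:comp}).
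\item Upper and lower bounds that identify the predicted exponent $N^{-1}$, and
coalescence at all separations $o(\sqrt N)$ in most directions
(Theorem \ref{t:exp} and Corollary \ref{c:most}).
\item A lower bound on transversal fluctuations (Theorem \ref{t:tube}).
\item A coalescence bound for semi-infinite geodesics that is simultaneous over an
interval of directions, and a proof that the exceptional directions form a set of
dimension zero (Theorems \ref{t:int} and \ref{t:dim}).
\end{enumerate}

The argument concerns a mixed difference $Q\ge0$ of four passage times that is positive
exactly when two geodesics are disjoint. This way of detecting disjointness is taken from
\cite{BGH21,BGH22,JRS23}. The mean of $Q$ is a second difference of the mean passage
time, so its sum over all endpoints telescopes, and $\E Q$ is typically of order $1/N$.
De Luca and Le Doussal \cite{DL} computed the mean non-crossing probability of two
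continuum polymers from an identity of this kind. At zero temperature the mean of $Q$
does not bound $\P(Q>0)$, because $Q$ could be positive and extremely small. Our main
work is to exclude this. We show that, conditionally on an event of disjointness of
probability $p$, the variable $Q$ is unlikely to be much smaller than $1/\log(2/p)$.

The proof uses two modifications of the weights, each of which can be undone without
searching over the volume of the system. The first shows that one geodesic can be joined
from the other, at nearly optimal cost, in only logarithmically many places. The second
penalizes the best such place and leaves both geodesics intact. Counting through
multi-valued maps goes back at least to Kesten \cite{Kes}, the averaging over the size of
a perturbation is in the spirit of Wegner \cite{Weg}, and weight perturbations are also
the basis of \cite{DEP}.

We point out two limitations.

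(a) We do not prove the jump condition. At resolution $1/n$ in the direction, we bound
the expected number of changes of a Busemann increment by $O(\log n)$, while the jump
condition requires finitely many changes. Nor do we reach the predicted separation
$N^{2/3}$.

(b) The bounds of order $1/N$ hold for most directions and not for each prescribed one,
and weights that are bounded above are not covered. At large separations we prove that
geodesics meet. The conclusion of \cite{DEP}, in a different model and at smaller
separations, is the stronger one that they overlap for most of their length.

\subsubsection*{Organization of the paper}
Section \ref{s:main} defines the model and states the results. Section \ref{s:prelim}
contains deterministic facts about geodesics and the known results that we use.
Section \ref{s:land} develops the two modifications and proves the basic inequality.
The main theorems are derived from it in Section \ref{s:proofs}.

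\subsubsection*{Notation and conventions}
The basis vectors of $\Z^2$ are $e_1$ and $e_2$, and $x\le y$ is the coordinatewise
order. We write $\vx in=(i,n-i)$, and call $n$ the \emph{level} and $i$ the
\emph{position} of this vertex. On a given level, left and right refer to smaller and
larger positions. The vertex of an up-right path $\pi$ on level $n$ is $\pi_n$. From one
level to the next, the position along such a path increases by $0$ or $1$. Throughout,
\begin{equation}\label{psi}
\psi(q)=q\log(e/q)\quad\text{for }0<q\le1,\qquad \psi(0)=0,\qquad
\psi(q)=1\quad\text{for }q>1 .
\end{equation}
The function $\psi$ is continuous, concave and nondecreasing. It satisfies
$\psi(q)\ge q\wedge1$, and $\psi(aq)\le a\psi(q)$ for $a\ge1$. Constants $C$ and $c$ can
change from line to line.

\section{Main results}\label{s:main}

\subsection{The corner growth model with general weights}

Let $\{\w_z\}_{z\in\Z^2}$ be i.i.d.\ real random variables with density $f$. The weight
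of an up-right path is the sum of $\w_z$ over its vertices, both endpoints included. For
$x\le y$, the \emph{last-passage value} $G_{x,y}$ is the largest weight of an up-right
path from $x$ to $y$. The maximizing path is almost surely unique. It is called the
\emph{geodesic} and denoted by $\gamma^{x,y}$.

We make two assumptions. The first is
\begin{equation}\label{mom}
\E|\w_0|^{p_0}<\infty\quad\text{for some }p_0>4.
\end{equation}
The second is that, for some $c_0\in(0,1]$,
\begin{equation}\label{reg}
f(t+s)\ge c_0f(t)\qquad\text{for all }t\in\R\text{ and }0\le s\le 3 .
\end{equation}
The number $3$ is only a normalization. If the inequality holds for $s$ in some interval
$[0,r]$, then iteration gives \eqref{reg} with a smaller constant.

Assumption \eqref{reg} holds for gamma laws with shape at least one, and for the Laplace,
logistic, Gumbel, log-normal and Pareto laws. It also holds for $X+Y$, where $X$ is an
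arbitrary random variable and $Y$ is an independent exponential variable of any rate
$\lambda$. Indeed, in that case $f(t)=\E[\lambda e^{-\lambda(t-X)};X\le t]$, and so
$f(t+s)\ge e^{-\lambda s}f(t)$. Hence the laws that satisfy \eqref{mom} and \eqref{reg}
are weakly dense among all laws on $\R$. Gaussian weights are treated in
Remark \ref{r:gauss}.

The \emph{shape function} is
\begin{equation}\label{shape}
g(t)=\lim_{N\to\infty}N^{-1}\,\E G_{0,\vx{\fl{tN}}N},\qquad 0\le t\le 1 .
\end{equation}
Under \eqref{mom} this limit exists and is finite and concave \cite{Mar}, and $g$ is
continuously differentiable on $(0,1)$ \cite[Theorem 2.1]{JRS26a}. We identify a
direction $(t,1-t)$ with the number $t$.

\subsection{Coalescence estimates for finite geodesics}

Fix $N\ge1$, vertices $x,x'$ on level $0$, and vertices $y,y'$ on level $N$. Call the
quadruple $(x,x';y,y')$ \emph{admissible} if $x$ is strictly left of $x'$, $y$ is
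strictly left of $y'$, and $x,x'\le y,y'$. For an admissible quadruple put
\begin{equation}\label{Q}
Q=Q(x,x';y,y')=G_{x,y}+G_{x',y'}-G_{x,y'}-G_{x',y}.
\end{equation}
If $\gamma^{x,y}$ and $\gamma^{x',y'}$ share a vertex, then every geodesic from the
segment $[x,x']$ to the segment $[y,y']$ goes through that vertex (Lemma \ref{l:order}).
The first theorem bounds the probability of the opposite event.

\begin{theorem}\label{t:comp}
There is a constant $C$ that depends only on $c_0$ such that, for all $N$ and all
admissible quadruples,
\[
\P\bigl\{\gamma^{x,y}\cap\gamma^{x',y'}=\varnothing\bigr\}\le C\,\psi(\E Q).
\]
\end{theorem}

The right-hand side involves only mean passage times, and it can be summed without any
information on the curvature of $g$. For an interval $I=[\alpha,\beta]$ with
$0<\alpha<\beta<1$, let
\[
I_N=\Z\cap[\alpha N,\beta N]\qquad\text{and}\qquad
a_I=\tfrac12\min\{\alpha,1-\beta\}.
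\]
For $m\in I_N$ and integers $1\le k,l\le a_IN$, define
\[
p_N(m;k,l)=\P\bigl\{\gamma^{\vx00,\vx mN}\cap\gamma^{\vx k0,\vx{m+l}N}=\varnothing\bigr\}.
\]

\begin{theorem}\label{t:exp}
For each such $I$ there are constants $C$ and $N_0$, depending only on $I$ and $f$, such
that for all $N\ge N_0$ and $1\le k,l\le a_IN$,
\begin{equation}\label{exp-ub}
\frac1{|I_N|}\sum_{m\in I_N}p_N(m;k,l)\le C\,\psi\Bigl(\frac{kl}N\Bigr).
\end{equation}
If $g$ is not affine on $I$, then in addition
\begin{equation}\label{exp-lb}
\frac1{|I_N|}\sum_{m\in I_N}p_N(m;k,l)\ge\frac{l}{CN}.
\end{equation}
In particular, in the latter case
\[
\frac1{CN}\le\frac1{|I_N|}\sum_{m\in I_N}p_N(m;1,1)\le\frac{C\log (eN)}{N}.
\]
\end{theorem}

For $k=1$ the two bounds agree up to a logarithm over the whole range of $l$. The
condition for \eqref{exp-lb} holds once $I$ is large enough, because $g$ is symmetric
about $1/2$ and not constant. Away from a small set of endpoints, the upper bound holds
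pointwise and for all separations together.

\begin{corollary}\label{c:most}
For each $I$ there are constants $C$ and $N_0$ with the following property. For
$N\ge N_0$ and $0<\e<1$ there is a deterministic set $I_N(\e)\subset I_N$ with
$|I_N(\e)|\ge(1-\e)|I_N|$ such that
\[
p_N(m;k,l)\le C\,\psi\Bigl(\frac{kl}{\e N}\Bigr)
\qquad\text{for all }m\in I_N(\e)\text{ and }1\le k,l\le a_IN .
\]
\end{corollary}

Thus, for $m\in I_N(\e)$ and $kl=o(N)$, all geodesics between the two segments have a
common vertex with probability tending to one. Since a geodesic meets its translates, it
cannot be confined to a narrow tube.

\begin{theorem}\label{t:tube}
For each $I$ there are constants $C$ and $N_0$ with the following property. Let
$N\ge N_0$, $0<\e<1$, $m\in I_N(\e)$, and $\gamma=\gamma^{\vx00,\vx mN}$. Then for every
integer $w\ge1$ and every deterministic sequence $\Gamma_0,\dotsc,\Gamma_N$,
\[
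\P\Bigl\{\max_{0\le n\le N}|\gamma_n\cdot e_1-\Gamma_n|\le w\Bigr\}
\le\frac C\e\Bigl(\frac{w^2\log N}{N}\Bigr)^{1/3}.
\]
\end{theorem}

\subsection{Coalescence estimates for semi-infinite geodesics in all directions}

A semi-infinite up-right path $\pi$ is a \emph{semi-infinite geodesic} if each of its
finite segments is a geodesic. It is \emph{directed into} a set $J\subset[0,1]$ if all
limit points of $(\pi_n\cdot e_1)/n$ lie in $J$, and it is \emph{$t$-directed} if
$J=\{t\}$. Two semi-infinite paths \emph{coalesce} if they agree on all high enough
levels.

For $k\ge1$ and $J=[s,t]\subset(0,1)$, let $\cS_k(J)$ be the event that there exist two
disjoint semi-infinite geodesics that start in $\{\vx00,\dotsc,\vx k0\}$ and are both
directed into $J$. Their directions are allowed to depend on the weights. This event is
analytic, hence measurable for the completed probability measure. The Busemann functions
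$B^t$ in the next statement are recalled in Theorem \ref{t:buse}.

\begin{theorem}\label{t:int}
There is a constant $C$ that depends only on $c_0$ such that, for all $k\ge1$ and
$0<s\le t<1$,
\begin{align}
\P\bigl(\cS_k([s,t])\bigr)&\le C\,\psi\bigl(k(g'(s)-g'(t))\bigr),\label{int1}\\
\P\bigl\{B^s(\vx00,\vx k0)\ne B^t(\vx00,\vx k0)\bigr\}
&\le C\,\psi\bigl(k(g'(s)-g'(t))\bigr).\label{int2}
\end{align}
\end{theorem}

For exponential weights and $k=1$, the probability in \eqref{int2} is of order
$g'(s)-g'(t)$ when $s$ and $t$ stay in a compact subinterval \cite{FS}. So in that case
the bound is sharp apart from the logarithm in $\psi$.

Let $\cN$ be the random set of $t\in(0,1)$ for which there exist two $t$-directed
semi-infinite geodesics that do not coalesce. For exponential weights $\cN$ is countable
and dense \cite{JRS23}. For general weights, coalescence in each fixed direction shows
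that $\cN$ is a Lebesgue null set, but it gives no bound on the dimension.

\begin{theorem}\label{t:dim}
Divide $I=[\alpha,\beta]\subset(0,1)$ into $n$ closed intervals of equal length, and let
$Z_{k,n}$ be the number of these intervals $J$ for which $\cS_k(J)$ occurs. Then
\begin{equation}\label{cells}
\E Z_{k,n}\le Ck\log(en)
\end{equation}
for a constant $C$ that depends only on $I$ and $f$. Almost surely, $\cN$ has Hausdorff
dimension zero and packing dimension zero.
\end{theorem}

\section{Preliminaries on the corner growth model}\label{s:prelim}

\subsection{Nonrandom properties}

The difference between the positions of two up-right paths changes by at most one per
level. Therefore two paths cannot exchange their left-right order without sharing a
vertex. The two lemmas below are standard consequences of this.

\begin{lemma}\label{l:order}
Suppose that all point-to-point geodesics are unique. Let $u$ be weakly left of $u'$ on
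one level, let $v$ be weakly left of $v'$ on a higher level, and assume $u\le v$ and
$u'\le v'$. Then $\gamma^{u,v}$ is weakly left of $\gamma^{u',v'}$ on every level.
\end{lemma}

\begin{proof}
If the order is strictly reversed on some level, then the paths share a vertex below that
level and another above it. This gives two geodesics between those vertices.
\end{proof}

\begin{lemma}\label{l:Q}
For every admissible quadruple and all weights, $Q\ge0$. If $\gamma^{x,y}$ and
$\gamma^{x',y'}$ are unique, then $Q>0$ if and only if they are disjoint.
\end{lemma}

\begin{proof}
A geodesic from $x$ to $y'$ and a geodesic from $x'$ to $y$ must share a vertex.
Exchanging their parts after that vertex produces paths from $x$ to $y$ and from $x'$ to
$y'$ with the same total weight. Hence $Q\ge0$. If $Q=0$, then the two new paths are
geodesics, and they intersect. Conversely, if $\gamma^{x,y}$ and $\gamma^{x',y'}$
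intersect, the same exchange shows that $Q\le0$.
\end{proof}

By its definition, $Q$ is additive under subdivision of either segment:
\begin{equation}\label{add}
Q(\vx00,\vx k0;\vx mN,\vx{m+l}N)
=\sum_{i=0}^{k-1}\sum_{j=0}^{l-1}Q(\vx i0,\vx{i+1}0;\vx{m+j}N,\vx{m+j+1}N).
\end{equation}

\subsection{Mean passage times}

Put
\[
F_N(m)=\E G_{0,\vx mN},\qquad d_N(m)=F_N(m)-F_N(m-1),\qquad
\kappa_N(m)=d_N(m)-d_N(m+1).
\]
By translation invariance, $\kappa_N(m)$ is the mean of
$Q(\vx00,\vx10;\vx mN,\vx{m+1}N)$ for $1\le m\le N-1$. Thus $\kappa_N\ge0$, and $F_N$ is
concave. Let $q_N(m;k,l)$ denote the mean of the left-hand side of \eqref{add}. Then
\begin{equation}\label{qN}
q_N(m;k,l)=\sum_{i=0}^{k-1}\sum_{j=0}^{l-1}\kappa_N(m+j-i)
=\sum_{i=0}^{k-1}\bigl[d_N(m-i)-d_N(m+l-i)\bigr].
\end{equation}

\begin{lemma}\label{l:slope}
If $m_N/N\to t\in(0,1)$, then $d_N(m_N)\to g'(t)$.
\end{lemma}

\begin{proof}
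Fix a small $h>0$. By concavity, for large $N$ the number $d_N(m_N)$ lies between the
slopes of the chords of $F_N$ over $[\fl{(t+h)N},\fl{(t+2h)N}]$ and over
$[\fl{(t-2h)N},\fl{(t-h)N}]$. By \eqref{shape} these slopes converge to the slopes of the
corresponding chords of $g$. Now let $h\to0$.
\end{proof}

\subsection{Busemann functions}

The following result is used only for \eqref{exp-lb} and \eqref{int2}. It is contained in
\cite[Theorem 3.4]{JRS26b}, which combines the differentiability of $g$ with earlier work
on Busemann functions.

\begin{theorem}\label{t:buse}
Assume \eqref{mom} and fix $t\in(0,1)$. Almost surely, the limit
\[
B^t(x,x')=\lim_{N\to\infty}\bigl(G_{x,\vx{\fl{tN}}N}-G_{x',\vx{\fl{tN}}N}\bigr)
\]
exists for all $x,x'\in\Z^2$. It is integrable, and $\E B^t(\vx00,\vx k0)=kg'(t)$.
\end{theorem}

\section{Landing estimates}\label{s:land}

This section proves Theorem \ref{t:comp}. Fix an admissible quadruple $(x,x';y,y')$. Let
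$\Lambda$ be the set of vertices with level between $0$ and $N$ and position between
those of $x$ and $y'$. It has at most $(N+1)^2$ elements and contains all the paths that
we consider. We regard $\w$ as a point of $\R^\Lambda$.

At no extra cost we can work with a truncated form of \eqref{reg}. Let $K\in\R\cup\{\infty\}$
and assume only that
\begin{equation}\label{regK}
f(t+s)\ge c_0f(t)\qquad\text{for all }t\le K+1\text{ and }0\le s\le3 .
\end{equation}
Write $H_K=\{\w:\w_z\le K\text{ for all }z\in\Lambda\}$. For Theorem \ref{t:comp} take
$K=\infty$, so that $H_K$ and $H_{K+1}$ are the whole space. Suppose that
$v\in[0,3]^\Lambda$ has at most $j$ nonzero coordinates. A change of variables and
\eqref{regK} give
\begin{equation}\label{shift}
\P(A+v)=\int_A\prod_{z\in\Lambda}f(\w_z+v_z)\,d\w\ \ge\ c_0^{\,j}\,\P(A)
\qquad\text{for Borel sets }A\subset H_{K+1}.
\end{equation}

Let $\cD$ be the set of $\w$ for which the geodesics $L=\gamma^{x,y}$ and
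$R=\gamma^{x',y'}$ are unique and disjoint. On $\cD$, the path $L$ is strictly left of
$R$ on every level.

Every path from $x$ to $y'$ starts off $R$ and ends on $R$. We say that it \emph{lands at
level $n$} if $R_n$ is its first vertex on $R$. For $1\le n\le N$, let $U_n(\w;R)$ be the
largest weight of a path from $x$ to $y'$ that lands at level $n$. If there is no such
path, put $U_n(\w;R)=-\infty$. This definition makes sense for every weight configuration
and every path $R$ from $x'$ to $y'$, and we always have
\begin{equation}\label{GU}
G_{x,y'}(\w)=\max_{1\le n\le N}U_n(\w;R).
\end{equation}
For $\w\in\cD$ define the set of \emph{nearly optimal landing levels} and its size by
\[
\cL(\w)=\{n:U_n(\w;R)\ge G_{x,y'}(\w)-1\}\qquad\text{and}\qquad\nu(\w)=|\cL(\w)|.
\]

The first lemma shows that $\nu$ has an exponential tail, uniformly in $N$. The idea is
to raise the weight of $R$ at a subset of the nearly optimal landing levels. This may
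destroy the disjointness of the geodesics. Nevertheless, the original pair $(L,R)$ and
the chosen subset can be read off from the new configuration.

\begin{lemma}\label{l:count}
For every integer $j\ge0$,
\[
\E\Bigl[\binom{\nu}{j};\,\cD\cap H_{K+1}\Bigr]\le c_0^{-j}.
\]
\end{lemma}

\begin{proof}
The case $j=0$ is trivial, so fix $j\ge1$. Consider triples $\tau=(L,R,S)$, where $L$ is
a path from $x$ to $y$, $R$ is a path from $x'$ to $y'$ disjoint from $L$, and
$S\subset\{1,\dotsc,N\}$ has $j$ elements. Let $A_\tau$ be the set of
$\w\in\cD\cap H_{K+1}$ whose two geodesics are $L$ and $R$ and for which
$S\subset\cL(\w)$. Put
\[
v_\tau=3\sum_{n\in S}\ind_{R_n}.
\]
We claim that the sets $A_\tau+v_\tau$ are pairwise disjoint. The claim and \eqref{shift}
give
\[
\E\Bigl[\binom{\nu}{j};\,\cD\cap H_{K+1}\Bigr]=\sum_\tau\P(A_\tau)
\le c_0^{-j}\sum_\tau\P(A_\tau+v_\tau)\le c_0^{-j},
\]
which is the assertion of the lemma. To prove the claim, take $\w\in A_\tau$ and set
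$\w'=\w+v_\tau$. We recover $\tau$ from $\w'$.

\smallskip
\emph{Recovering $L$ and $R$.} Consider the pairs of vertex-disjoint paths, one from $x$
to $y$ and one from $x'$ to $y'$. Under $\w$, the pair $(L,R)$ is the unique one of
largest total weight. A disjoint pair uses each vertex at most once, so its total weight
increases by at most $3j$ when $\w$ is replaced by $\w'$. The weight of $(L,R)$ increases
by exactly $3j$. Hence $(L,R)$ is the unique disjoint pair of largest weight under $\w'$.

\smallskip
\emph{Recovering $S$.} A path that lands at level $n$ avoids $R$ below level $n$. So its
weight increases by at most $3|S\cap[n,N]|$. Because $R$ is a geodesic under $\w$, the
maximum $U_n(\w;R)$, when finite, is attained by a path that follows $R$ from level $n$
onward. The weight of that path increases by exactly this amount. Therefore
\begin{equation}\label{Ushift}
U_n(\w';R)=U_n(\w;R)+3\,|S\cap[n,N]|.
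\end{equation}
List the elements of $S$ as $n_1>n_2>\dots>n_j$, and abbreviate $G=G_{x,y'}(\w)$ and
$G'=G_{x,y'}(\w')$. Since $S\subset\cL(\w)$, equations \eqref{GU} and \eqref{Ushift} give,
for $1\le i\le j$,
\[
U_{n_i}(\w';R)\ge G-1+3i,\qquad\quad
U_n(\w';R)\le G+3i-3\quad\text{for }n>n_i ,
\]
and also $G-1+3j\le G'\le G+3j$. The number $G'-3(j-i)-1$ thus lies in
$[G+3i-2,\;G+3i-1]$. It follows that
\[
n_i=\max\bigl\{n:U_n(\w';R)\ge G'-3(j-i)-1\bigr\}.
\]
The right-hand side is determined by $\w'$, $R$, $i$ and $j$. This proves the claim.
\end{proof}

The second lemma bounds the probability that $Q$ is small on $\cD$. This time the
modification preserves both geodesics. It raises one vertex of each, in such a way that
the best path from $x$ to $y'$ passes between the two raised vertices.

\begin{lemma}\label{l:small}
For every $\e>0$,
\[
\P\bigl(\cD\cap H_K\cap\{Q\le\e\}\bigr)\le c_0^{-2}\,\e\;\E\bigl[\nu;\,\cD\cap H_{K+1}\bigr].
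\]
\end{lemma}

\begin{proof}
Consider triples $\tau=(L,R,n)$, where $(L,R)$ is a disjoint pair as above and some path
from $x$ to $y'$ lands on $R$ at level $n$. Let $B_\tau$ be the set of
$\w\in\cD\cap H_K$ such that the two geodesics are $L$ and $R$, the number $n$ is the
smallest maximizer in \eqref{GU}, and $Q(\w)\le\e$. These sets partition the event on the
left-hand side of the lemma. Put
\[
v_\tau=\ind_{R_{n-1}}+\ind_{L_n}.
\]
We need two geometric facts.
\begin{enumerate}[(a)]\itemsep=2pt
\item \emph{No up-right path contains both $R_{n-1}$ and $L_n$.} To see this, let $\pi$
land at level $n$. It starts to the left of $R$ and does not meet $R$ before level $n$,
so $\pi_{n-1}\cdot e_1\le R_{n-1}\cdot e_1-1$. Hence
\[
L_n\cdot e_1<R_n\cdot e_1=\pi_n\cdot e_1\le\pi_{n-1}\cdot e_1+1\le R_{n-1}\cdot e_1 .
\]
Positions do not decrease along an up-right path, and (a) follows.
\item \emph{A path that lands at level $n$ contains neither $R_{n-1}$ nor $L_n$.} Indeed,
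it avoids $R$ on level $n-1$, and on level $n$ it is at $R_n\ne L_n$.
\end{enumerate}

Let $\w\in B_\tau$ and $0\le s\le1$. By (a), adding $sv_\tau$ to $\w$ increases the weight
of every path by at most $s$. It increases the weights of $L$ and of $R$ by exactly $s$.
So $L$ and $R$ are still the unique geodesics under $\w+sv_\tau$. By (b),
\[
U_n(\w+sv_\tau;R)=U_n(\w;R)=G_{x,y'}(\w)\ge G_{x,y'}(\w+sv_\tau)-1 .
\]
Consequently $\w+sv_\tau$ belongs to
\[
B'_\tau=\{\w'\in\cD\cap H_{K+1}:\text{ the geodesics of $\w'$ are $L$ and $R$, and }
n\in\cL(\w')\}.
\]

Now fix $\w'\in\R^\Lambda$ and consider
\[
T_\tau(\w')=\{s\in[0,1]:\w'-sv_\tau\in B_\tau\}.
\]
We have just shown that this set is empty unless $\w'\in B'_\tau$. Suppose that $s_1<s_2$
both belong to it, and compare the four terms of \eqref{Q} as the configuration changes
from $\w'-s_2v_\tau$ to $\w'-s_1v_\tau$. In both configurations $G_{x,y}$ and $G_{x',y'}$
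are the weights of $L$ and $R$, so each increases by $s_2-s_1$. In both configurations
$G_{x,y'}=U_n(\,\cdot\,;R)$, and by (b) this does not change. By (a), $G_{x',y}$ increases
by at most $s_2-s_1$. Altogether,
\[
Q(\w'-s_1v_\tau)-Q(\w'-s_2v_\tau)\ge s_2-s_1 .
\]
Both values of $Q$ lie in $[0,\e]$, so $s_2-s_1\le\e$. We conclude that the Lebesgue
measure of $T_\tau(\w')$ is at most $\e\,\ind_{B'_\tau}(\w')$.

By \eqref{shift} and Fubini's theorem,
\[
c_0^2\,\P(B_\tau)\le\int_0^1\P(B_\tau+sv_\tau)\,ds
=\E\bigl[\operatorname{Leb}(T_\tau)\bigr]\le\e\,\P(B'_\tau).
\]
Sum over $\tau$, and note that $\sum_\tau\ind_{B'_\tau}=\nu\,\ind_{\cD\cap H_{K+1}}$.
\end{proof}

The two lemmas combine to give the following form of Theorem \ref{t:comp}.

\begin{theorem}\label{t:trunc}
Assume \eqref{regK} and $\E|\w_0|<\infty$. There is a constant $C$ that depends only on
$c_0$ such that
\[
\P(\cD)\le C\,\psi(\E Q)+5\,\P(H_K^c).
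\]
\end{theorem}

\begin{proof}
Let $p=\P(\cD\cap H_{K+1})$ and $q=\E Q$. Since $\P(\cD)\le p+\P(H_K^c)$, it is enough to
show that $p\le C\psi(q)+4\P(H_K^c)$. We may assume $p>0$.

The binomial theorem and Lemma \ref{l:count} give
\[
\E\bigl[(1+c_0/2)^{\nu};\,\cD\cap H_{K+1}\bigr]\le\sum_{j\ge0}2^{-j}=2 .
\]
Apply Jensen's inequality under the conditional law given $\cD\cap H_{K+1}$. This yields
\[
\E\bigl[\nu;\,\cD\cap H_{K+1}\bigr]\le\frac{p\log(2/p)}{\log(1+c_0/2)}.
\]
Set $C_1=c_0^{-2}/\log(1+c_0/2)$. By Lemma \ref{l:small} and Markov's inequality, for
every $\e>0$,
\[
p\le\P(H_K^c)+\P(Q>\e)+\P\bigl(\cD\cap H_K\cap\{Q\le\e\}\bigr)
\le\P(H_K^c)+\frac q\e+C_1\,\e\,p\log(2/p).
\]
Choose $\e=(2C_1\log(2/p))^{-1}$ and rearrange to get
\[
p\le2\,\P(H_K^c)+4C_1\,q\log(2/p).
\]
So either $p\le4\P(H_K^c)$, in which case we are done, or $p\le8C_1q\log(2/p)$. In the
second case $q>0$. If $q\le p$, then $p\le8C_1q\log(2/q)\le8C_1\psi(q)$. If $q>p$, then
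$p\le q\wedge1\le\psi(q)$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:comp}]
Geodesics are almost surely unique. Apply Theorem \ref{t:trunc} with $K=\infty$.
\end{proof}

For the next two proofs, let $J_N=\Z\cap[\alpha N/2,\,(1+\beta)N/2]$. If $m\in I_N$ and
$k,l\le a_IN$, then all the arguments of $\kappa_N$ in \eqref{qN} lie in $J_N$. The sum of
$\kappa_N$ over $J_N$ telescopes. By Lemma \ref{l:slope} it converges to
$g'(\alpha/2)-g'((1+\beta)/2)$. Hence there are constants $C_2$ and $N_0$ such that
\begin{equation}\label{tel}
\sum_{u\in J_N}\kappa_N(u)\le C_2\qquad\text{and}\qquad
|I_N|\ge\tfrac12(\beta-\alpha)N\qquad\text{for }N\ge N_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:exp}]
By \eqref{qN} and \eqref{tel}, $\sum_{m\in I_N}q_N(m;k,l)\le C_2kl$. Theorem \ref{t:comp}
and the concavity of $\psi$ give
\[
\frac1{|I_N|}\sum_{m\in I_N}p_N(m;k,l)
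\le C\,\psi\Bigl(\frac1{|I_N|}\sum_{m\in I_N}q_N(m;k,l)\Bigr)
\le C\,\psi\Bigl(\frac{C_2kl}{|I_N|}\Bigr).
\]
This implies \eqref{exp-ub}.

Suppose next that $g$ is not affine on $I$. Choose $\alpha<s<t<\beta$ with $g'(s)>g'(t)$,
and put
\[
Y_N=Q\bigl(\vx00,\vx10;\vx{\fl{sN}}N,\vx{\fl{tN}}N\bigr).
\]
By Theorem \ref{t:buse}, $Y_N$ converges almost surely to
$B^s(\vx00,\vx10)-B^t(\vx00,\vx10)$. This limit has mean $g'(s)-g'(t)>0$, so it is
positive with positive probability. By Fatou's lemma there is $c>0$ such that
$\P(Y_N>0)\ge c$ for all large $N$.

On the event $Y_N>0$, additivity \eqref{add} provides an integer $m_0$ with
$\fl{sN}\le m_0<\fl{tN}$ and
\[
Q(\vx00,\vx10;\vx{m_0}N,\vx{m_0+1}N)>0 .
\]
Let $l'=\min\{l,\fl{(s-\alpha)N/2}\}$. For large $N$, the $l'$ integers $m$ with
$m_0-l'<m\le m_0$ belong to $I_N$. For each of them, the positive term above appears in
the sum \eqref{add}, and the other terms are nonnegative. By Lemma \ref{l:Q}, the two
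geodesics in the definition of $p_N(m;k,l)$ are then disjoint. Taking expectations,
\[
\sum_{m\in I_N}p_N(m;k,l)\ge l'\,\P(Y_N>0)\ge c\,l' .
\]
Since $l\le N$, we have $l'\ge(s-\alpha)l/4$ for large $N$, and \eqref{exp-lb} follows.
The last display of the theorem is the case $k=l=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:most}]
Define the maximal function
\[
M(m)=\sup_{r\ge0}\frac1{2r+1}\sum_{u\in J_N:\,|u-m|\le r}\kappa_N(u),
\]
where $r$ ranges over the integers. The Hardy--Littlewood inequality and \eqref{tel} give
$|\{m:M(m)>\lambda\}|\le C/\lambda$ for all $\lambda>0$. So for a large enough constant
$C_3$, the set
\[
I_N(\e)=\{m\in I_N:M(m)\le C_3/(\e N)\}
\]
has at least $(1-\e)|I_N|$ elements.

In the double sum in \eqref{qN}, each value of $j-i$ occurs at most $\min\{k,l\}$ times,
and $|j-i|<\max\{k,l\}$. Therefore $q_N(m;k,l)\le2kl\,M(m)$. The result now follows from
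Theorem \ref{t:comp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tube}]
Let $u=w^2\log N/N$. We may assume $u\le1$. Put
\[
r=\lceil u^{-1/3}\rceil,\qquad d=2w+1,\qquad k=rd .
\]
Then $k\le6wu^{-1/3}$, and so $k^2/N\le36u^{1/3}/\log N$. In particular $k\le a_IN$ for
large $N$.

For $0\le j\le r$, let $A_j$ be the event that the geodesic from $\vx{jd}0$ to
$\vx{m+jd}N$ has position within $w$ of $\Gamma_n+jd$ on each level $n$. By translation
invariance, all $A_j$ have the probability that we wish to bound. If two of these events
occur, then the corresponding geodesics are disjoint. By Lemma \ref{l:order}, the
geodesics with indices $0$ and $r$ are then disjoint as well. Hence
\[
(r+1)\,\P(A_0)=\E\sum_{j=0}^r\ind_{A_j}\le1+r\,p_N(m;k,k).
\]
By Corollary \ref{c:most} and the properties of $\psi$,
\[
\P(A_0)\le\frac1r+C\,\psi\Bigl(\frac{k^2}{\e N}\Bigr)
\le u^{1/3}+\frac{Ck^2}{\e}\cdot\frac{\log(eN)}N\le\frac C\e\,u^{1/3}.\qedhere
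\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:int}]
Let $x=\vx00$ and $x'=\vx k0$. Take $0<s'<t'<1$ and put
\[
y_N=\vx{\fl{s'N}}N,\qquad y_N'=\vx{\fl{t'N}}N,\qquad Q_N=Q(x,x';y_N,y_N').
\]
This quadruple is admissible for large $N$. By \eqref{qN} and Lemma \ref{l:slope},
$\E Q_N\to k(g'(s')-g'(t'))$. Fatou's lemma, Lemma \ref{l:Q} and Theorem \ref{t:comp} give
\begin{equation}\label{liminf}
\P\{Q_N>0\text{ for all large }N\}\le C\,\psi\bigl(k(g'(s')-g'(t'))\bigr).
\end{equation}

The bound \eqref{int2} is trivial if $s=t$. If $s<t$, take $s'=s$ and $t'=t$. Then the
nonnegative variables $Q_N$ converge almost surely to $B^s(x,x')-B^t(x,x')$. When this
limit is nonzero, $Q_N>0$ for all large $N$. So \eqref{int2} follows from \eqref{liminf}.

For \eqref{int1} take $s'<s$ and $t'>t$. On $\cS_k([s,t])$, let $\pi$ and $\pi'$ be two
disjoint geodesics as in the definition of this event, with $\pi$ on the left. For all
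large $N$, the vertex $y_N$ is left of $\pi_N$ and the vertex $y_N'$ is right of
$\pi'_N$. By Lemma \ref{l:order}, $\gamma^{x,y_N}$ is then weakly left of $\pi$, and
$\gamma^{x',y_N'}$ is weakly right of $\pi'$. These two finite geodesics are therefore
disjoint, and $Q_N>0$. Thus \eqref{liminf} bounds $\P(\cS_k([s,t]))$. Let $s'\uparrow s$
and $t'\downarrow t$, and use the continuity of $g'$ and $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dim}]
Let $\delta_1,\dotsc,\delta_n$ be the amounts by which $g'$ decreases over the $n$
subintervals. Their sum is $\delta=g'(\alpha)-g'(\beta)$. By \eqref{int1} and the
concavity of $\psi$,
\[
\E Z_{k,n}\le C\sum_{i=1}^n\psi(k\delta_i)\le Cn\,\psi\Bigl(\frac{k\delta}n\Bigr)
\le Ck\,(\delta\vee1)\log(en).
\]
This is \eqref{cells}. By Markov's inequality and the Borel--Cantelli lemma, almost
surely $Z_{k,2^j}\le j^3$ for all large $j$. The random set
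\[
\cN_{k,I}=\{t\in I:\cS_k(\{t\})\text{ occurs}\}
\]
is covered by $Z_{k,2^j}$ intervals of length at most $2^{-j}$. Hence it almost surely has
upper box dimension zero. The same holds for the analogous set in which the starting
segment is translated by any vector of $\Z^2$.

By the uniqueness of finite geodesics, two semi-infinite geodesics that share infinitely
many vertices coalesce. So if two $t$-directed geodesics do not coalesce, they are
disjoint from some level onward. Their parts from that level onward are disjoint
$t$-directed geodesics that start in a common finite segment. It follows that $\cN$ is
contained in the union of the sets above, taken over all $k$, all translations, and all
$I$ with rational endpoints. This is a countable union of sets of upper box dimension
zero. Hence its packing dimension, and with it its Hausdorff dimension, is zero.
\end{proof}

\begin{remark}\label{r:gauss}
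Standard Gaussian weights do not satisfy \eqref{reg}, but Theorem \ref{t:trunc} applies to
them. Let $N\ge3$ and multiply all weights by $\sigma=\sqrt{\log N}$, which does not change
the geodesics. Take $K=4\sigma^2$. For $t\le K+1$ and $0\le s\le3$, the density $f_\sigma$
of the new weights satisfies
\[
\frac{f_\sigma(t+s)}{f_\sigma(t)}=\exp\Bigl(-\frac{2ts+s^2}{2\sigma^2}\Bigr)\ge e^{-20}.
\]
Moreover $\P(H_K^c)\le(N+1)^2N^{-8}$. In terms of the original weights we obtain
\[
\P\bigl\{\gamma^{x,y}\cap\gamma^{x',y'}=\varnothing\bigr\}
\le C\,\psi\bigl(\sqrt{\log N}\;\E Q\bigr)+CN^{-6}.
\]
The proof of Theorem \ref{t:exp} then gives \eqref{exp-ub} with $kl/N$ replaced by
$kl\sqrt{\log N}/N$. The proof of \eqref{exp-lb} did not use \eqref{reg}. So the
disjointness exponent equals $1$ for Gaussian weights as well.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{BBS} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen. Local stationarity in
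exponential last-passage percolation. \emph{Probab. Theory Related Fields} 180, 2021.

\bibitem{BGH21} R.~Basu, S.~Ganguly and A.~Hammond. Fractal geometry of Airy$_2$ processes
coupled via the Airy sheet. \emph{Ann. Probab.} 49, 2021.

\bibitem{BSS} R.~Basu, S.~Sarkar and A.~Sly. Coalescence of geodesics in exactly solvable
models of last passage percolation. \emph{J. Math. Phys.} 60, 2019.

\bibitem{BGH22} E.~Bates, S.~Ganguly and A.~Hammond. Hausdorff dimensions for shared
endpoints of disjoint geodesics in the directed landscape. \emph{Electron. J. Probab.} 27,
2022.

\bibitem{Cou} D.~Coupier. Multiple geodesics with the same direction.
\emph{Electron. Commun. Probab.} 16, 2011.

\bibitem{DL} A.~De Luca and P.~Le Doussal. Crossing probability for directed polymers in
random media. \emph{Phys. Rev. E} 92, 2015.

\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled. Coalescence of geodesics and the BKS
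midpoint problem in planar first-passage percolation. \emph{Geom. Funct. Anal.} 34, 2024.

\bibitem{FS} W.-T.~Fan and T.~Sepp\"al\"ainen. Joint distribution of Busemann functions in
the exactly solvable corner growth model. \emph{Probab. Math. Phys.} 1, 2020.

\bibitem{FP} P.~A.~Ferrari and L.~P.~R.~Pimentel. Competition interfaces and second class
particles. \emph{Ann. Probab.} 33, 2005.

\bibitem{GRS} N.~Georgiou, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Geodesics and the
competition interface for the corner growth model. \emph{Probab. Theory Related Fields}
169, 2017.

\bibitem{Ham} A.~Hammond. Exponents governing the rarity of disjoint polymers in Brownian
last passage percolation. \emph{Proc. Lond. Math. Soc.} 120, 2020.

\bibitem{JRS23} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Geometry of
geodesics through Busemann measures in directed last-passage percolation.
\emph{J. Eur. Math. Soc.} 25, 2023.

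\bibitem{JRS26a} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Differentiability
of the shape function in the planar corner growth model. arXiv:2611.33433, 2026.

\bibitem{JRS26b} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Geodesics with a
common direction in the planar corner growth model. arXiv:2612.13572, 2026.

\bibitem{Kes} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4,
1963.

\bibitem{LN} C.~Licea and C.~M.~Newman. Geodesics in two-dimensional first-passage
percolation. \emph{Ann. Probab.} 24, 1996.

\bibitem{Mar} J.~B.~Martin. Limiting shape for directed percolation models.
\emph{Ann. Probab.} 32, 2004.

\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential
first-passage limit shape. Preprint, github.com/openai/math, 2026.

\bibitem{Pim} L.~P.~R.~Pimentel. Duality between coalescence times and exit points in
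last-passage percolation models. \emph{Ann. Probab.} 44, 2016.

\bibitem{SS} T.~Sepp\"al\"ainen and X.~Shen. Coalescence estimates for the corner growth
model with exponential weights. \emph{Electron. J. Probab.} 25, 2020. arXiv:1911.03792.

\bibitem{Weg} F.~Wegner. Bounds on the density of states in disordered systems.
\emph{Z. Phys. B} 44, 1981.

\bibitem{Zha} L.~Zhang. Optimal exponent for coalescence of finite geodesics in
exponential last passage percolation. \emph{Electron. Commun. Probab.} 25, 2020.

\end{thebibliography}

\end{document}
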